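\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Dominated bundles and symplectic centers]
{Integrability of two-dimensional dominated bundles and symplectic centers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a two-dimensional dominated bundle of a $C^1$ diffeomorphism of a closed manifold is always integrable: every point lies on a $C^1$ surface tangent to it. The dimension of the manifold is arbitrary, and no regularity, bunching or volume condition is assumed. We also prove that the center, center-stable and center-unstable bundles of a partially hyperbolic symplectomorphism with two-dimensional center are integrable.
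\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $M$ be a closed Riemannian manifold and $E\subset TM$ a continuous distribution. An \emph{integral manifold} of $E$ is a $C^1$ submanifold whose tangent space is $E$ at each of its points. The distribution is \emph{integrable} if every point lies on an integral manifold, and \emph{uniquely integrable} if, in addition, any two integral manifolds meet in a set which is open in both. In rank one integrability is automatic, by Peano's theorem. In rank two it can fail at every point, as it does for a contact structure, and the Frobenius criterion which decides the matter involves derivatives of $E$. The invariant distributions of dynamical systems usually have no derivatives. We show that, in rank two and in any codimension, domination alone gives an existence theorem as general as Peano's.

Throughout, $\varphi:M\to M$ is a $C^1$ diffeomorphism, and all decompositions of $TM$ are continuous and $D\varphi$-invariant.

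\subsection{Two-dimensional dominated bundles}
A decomposition $TM=E\oplus F$ into non-zero bundles is \emph{dominated} if there are $C>0$ and $\theta\in(0,1)$ such that
\begin{equation}\label{eq:dom}
\|D\varphi^n|_{E_w}\|\le C\theta^n\, m(D\varphi^n|_{F_w})\qquad\text{for all } w\in M,\ n\ge0,
\end{equation}
where $m$ is the co-norm. A continuous map $\iota:\Sigma\to M$ from a manifold is \emph{complete in} an open set $V\subset M$ if a path $\gamma:[0,1)\to\Sigma$ has a limit in $\Sigma$ whenever $\iota\circ\gamma$ has finite length and converges to a point of $V$.

\begin{thm}\label{thm:two}
Let $M$ be a closed manifold of any dimension, $\varphi$ a $C^1$ diffeomorphism and $E\oplus F$ a dominated decomposition with $\dim E=2$. Then $E$ is integrable. Moreover, there is a finite set $Y\subset M$ such that every point of $M\setminus Y$ lies on an immersed integral surface which is complete in $M\setminus Y$.
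\end{thm}

Replacing $\varphi$ by $\varphi^{-1}$ gives the same conclusion for $F$ when $\dim F=2$. In local coordinates, an integral surface through a given point is a graph which solves an ordinary differential equation along each ray. Hence Theorem~\ref{thm:two} has the following consequence.

\begin{cor}\label{cor:lip}
If, in addition, $E$ is Lipschitz, then it is uniquely integrable.
\end{cor}

Luzzatto, T\"ureli and War \cite{LTW1} proved Corollary~\ref{cor:lip} when $\dim M=3$, $\varphi$ is $C^2$ and the decomposition is also volume dominated. Theorem~\ref{thm:two} shows that their Lipschitz assumption is needed only for uniqueness, and that the three other assumptions can be removed.

\subsection{Symplectic diffeomorphisms}
A decomposition $E^s\oplus E^c\oplus F$ is dominated if both $E^s\oplus(E^c\oplus F)$ and $(E^s\oplus E^c)\oplus F$ are. It is \emph{partially hyperbolic} if moreover $E^s$ is uniformly contracted and $F=E^u$ is uniformly expanded. The center bundle $E^c$ is not extremal, so Theorem~\ref{thm:two} does not apply to it, and a two-dimensional center need not be integrable (see Section~\ref{sec:examples}). In the symplectic category it is.

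\begin{thm}\label{thm:symp}
Let $\varphi$ be a $C^1$ symplectomorphism of a closed symplectic manifold, with a partially hyperbolic decomposition $E^s\oplus E^c\oplus E^u$ such that $\dim E^c=2$ and $\dim E^s=\dim E^u$. Then $E^c$, $E^s\oplus E^c$ and $E^c\oplus E^u$ are integrable.
\end{thm}

\subsection{Bounded center area}
Theorem~\ref{thm:symp} is deduced from a more general statement, in which only the growth of area along the center is restricted.

\begin{thm}\label{thm:area}
Let $E^s\oplus E^c\oplus F$ be a dominated decomposition for a $C^1$ diffeomorphism of a closed manifold, with $E^s$ uniformly contracted and $\dim E^c=2$. Suppose that
\begin{equation}\label{eq:area}
\sup_{w\in M,\ n\ge0}\big|\det (D\varphi^n|_{E^c_w})\big|<\infty .
\end{equation}
Then $E^s\oplus E^c$ is integrable, and every point is the center of an integral disc of a fixed radius.
\end{thm}

Earlier integrability results for dominated bundles are mainly of three kinds. The first assumes that the bundle is at least Lipschitz, adds a bunching or volume condition, and applies a Frobenius theorem \cite{BW,Ha,Pa,LTW1}. (The Frobenius theorem itself holds for Lipschitz \cite{Si} and even log-Lipschitz \cite{Yao} bundles.) The second restricts the growth of \emph{lengths} along the bundle. This covers the stable manifold theorem \cite{HPS}, Brin's theorem on isometric centers \cite{Br}, and its extension to linear growth \cite{LTW2}. The third, due to Brin, Burago and Ivanov \cite{BBI,BI}, treats one-dimensional centers by saturating a curve with strong stable leaves. In Theorems~\ref{thm:two}--\ref{thm:area} the two-dimensional bundle is only continuous, may expand lengths exponentially, and need not contain an invariant line. Its codimension is arbitrary, so there is also no order among nearby integral manifolds of the kind used in \cite{BI}.

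\subsection{The role of the assumptions}\label{sec:examples}
Uniqueness cannot be added to Theorem~\ref{thm:two}: the examples of \cite{HHU,BGHP} have two-dimensional dominated bundles which are not uniquely integrable.

The assumptions on rank and area cannot be omitted. Smale's Anosov automorphism of a six-dimensional nilmanifold \cite{Sm} has exponents $\pm a,\pm b,\pm(a+b)$ with $0<a<b$, and the bracket of the directions $a$ and $b$ is the direction $a+b$; see \cite{BW}. Let $E^s$ be the sum of the contracted directions, $E^c$ the sum of the directions $a$ and $b$, and $F$ the remaining line. Then $E^s\oplus E^c$ is a dominated bundle of rank five with no integral manifold, and all the assumptions of Theorem~\ref{thm:area} hold except \eqref{eq:area}. We do not know whether Theorem~\ref{thm:two} extends to ranks three and four.

Finally, it is essential that $\varphi$ be invertible. The expanding map $(x,y,z)\mapsto(2x,2y,4z)$ of a Heisenberg nilmanifold preserves a contact structure which is dominated by the $z$-direction.

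\section{Strategy and overview of the proof}

We first deduce Theorem~\ref{thm:symp} from Theorem~\ref{thm:area}. We then reduce Theorems~\ref{thm:two} and~\ref{thm:area} to two Propositions, which are proved in Sections~\ref{sec:triangles} and~\ref{sec:area}. The letter $C$ denotes constants which depend only on $M$, $\varphi$ and the decomposition.

\subsection{Symplectic implies bounded center area}
Choose a metric compatible with the symplectic form. The singular values of $D\varphi^n$ then come in reciprocal pairs, so the two middle ones have product $1$. The angles between the three bundles are bounded below, the decomposition is dominated, and $\dim E^s=\dim E^u$. Therefore these two singular values agree, up to bounded factors, with those of $D\varphi^n|_{E^c}$. Thus \eqref{eq:area} holds for $\varphi$ and for $\varphi^{-1}$, and Theorem~\ref{thm:area} gives integral manifolds of $E^s\oplus E^c$ and of $E^c\oplus E^u$ through any point. They are transverse, and their intersection is an integral manifold of $E^c$. This proves Theorem~\ref{thm:symp}.

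\subsection{Almost integral manifolds}
Let $E$ have rank $p$. A vector is \emph{within $\beta$} of $E$ if its angle with $E$ is at most $\beta$, and a subspace or $C^1$ submanifold is within $\beta$ of $E$ if all its (tangent) vectors are. A \emph{$\beta$-flat manifold} is a continuous, locally injective map $\iota:\Sigma\to M$ from a connected Hausdorff $p$-manifold with the following property. For each $s\in\Sigma$, every limit of directions of chords from $\iota(s')$ to $\iota(s'')$, as $s'\ne s''$ tend to $s$, is within $\beta$ of $E_{\iota(s)}$. For a $C^1$ immersion this just means being within $\beta$ of $E$.

A $C^1$ diffeomorphism acts on limits of chords by its derivative. So if $E\oplus F$ is dominated and $\beta$ is small, \eqref{eq:dom} gives
\begin{equation}\label{eq:cone}
\iota \text{ is $\beta$-flat}\quad\Longrightarrow\quad \varphi^{-n}\circ\iota\text{ is $C\theta^n\beta$-flat}.
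\end{equation}
Also, if $\iota$ is complete in $V$ then $\varphi^{-n}\circ\iota$ is complete in $\varphi^{-n}(V)$.

The \emph{adapted chart} at $w$ is given by $\exp_w$, with coordinates $(x,z)\in E_w\times E_w^\perp$. Fix $\rho_0,\beta_0>0$ so small that, in the region $|x|,|z|\le3\rho_0$ of every adapted chart, non-zero vectors within $\beta_0$ of $E$ satisfy $|dz|<|dx|/2$. If $\iota$ is $\beta_0$-flat, then in this region $x\circ\iota$ is locally injective, hence a local homeomorphism, and $\Sigma$ is locally the graph of a $\frac12$-Lipschitz function.

We shall use the following standard fact. If every path of a continuous family lifts through a local homeomorphism of Hausdorff manifolds, with continuously varying initial points, then the lifts vary continuously.

\begin{lem}\label{lem:graph}
Let $\iota:\Sigma\to M$ be $\beta_0$-flat and complete in $V$. Suppose that $\iota(o)=(0,z_0)$ in an adapted chart, that $\rho,|z_0|\le\rho_0$, and that $V$ contains
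\[
K(z_0,\rho)=\{(x,z): |x|\le\rho,\ |z-z_0|\le|x|\}.
\]
Then $\iota$ maps a neighbourhood of $o$ homeomorphically onto the graph of a $\frac12$-Lipschitz function on $\{|x|<\rho\}$.
\end{lem}

\begin{proof}
Lift a segment from $0$ to a point of $\{|x|<\rho\}$ through $x\circ\iota$, starting at $o$. The image of any partial lift has finite length and stays in $K(z_0,\rho)$. By completeness the whole segment lifts. The endpoints of these lifts form a continuous section of $x\circ\iota$.
\end{proof}

\begin{lem}\label{lem:limit}
Work in a chart in which $E$ is given by $dz=a(x,z)\,dx$. Let $u_j$ be uniformly Lipschitz functions on a ball, whose graphs lie in a compact part of the chart and are $\beta_j$-flat with $\beta_j\to0$. Then a subsequence converges to a $C^1$ function whose graph is an integral manifold of $E$.
\end{lem}

\begin{proof}
A subsequence converges uniformly to some $u$. Since $Du_j-a(x,u_j)\to0$ in $L^\infty$, we have $Du=a(x,u)$ weakly. The right hand side is continuous, so $u$ is $C^1$.
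\end{proof}

\subsection{Domination implies integrability in rank two}
The key to Theorem~\ref{thm:two} involves no dynamics, and holds even for contact structures. A set is \emph{$\delta$-dense} if every point of $M$ is within distance $\delta$ of it.

\begin{prop}\label{prop:punctured}
Let $E$ be any continuous distribution of rank two on a closed manifold $M$, and let $\alpha>0$. There is $\delta>0$ such that, for every finite $\delta$-dense set $X\subset M$ and every $y\in M$, some $\alpha$-flat surface passes through $y$ and is complete in $M\setminus X$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix a small $\alpha$ and a set $X$ as in Proposition~\ref{prop:punctured}. Given $w\in M$ and $n\ge0$, take such a surface through $\varphi^n(w)$ and pull it back. By \eqref{eq:cone} we obtain a $C\theta^n\alpha$-flat surface through $w$ which is complete in $M\setminus\varphi^{-n}(X)$. The sets $\varphi^{-n}(X)$ all have the same cardinality. So along some sequence $n_j\to\infty$ they converge to a finite set $Y$.

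Let $w_0\in M$ and use the adapted chart at $w_0$. Choose $\rho\le\rho_0$ so that the ball of radius $3\rho$ about $w_0$ contains no point of $Y$ except possibly $w_0$. If $0<|z_0|<\rho$, then $K(z_0,\rho)$ does not contain the origin. It therefore misses $Y$, and misses $\varphi^{-n_j}(X)$ for large $j$. Lemmas~\ref{lem:graph} and~\ref{lem:limit} give an integral graph over $\{|x|<\rho\}$ through $(0,z_0)$. Letting $z_0\to0$ and using Lemma~\ref{lem:limit} again, we get an integral graph through $w_0$. Hence $E$ is integrable.

For the last statement, let $w\notin Y$ and let $\iota_j:\Sigma_j\to M$ be the pulled back surfaces for the times $n_j$, with $\iota_j(o_j)=w$. Give $\Sigma_j$ the induced length metric $d_j$, and take limits along a fixed non-principal ultrafilter. Consider the sequences $(s_j)$ in which $s_j\in\Sigma_j$ is joined to $o_j$ by a path of bounded length whose image stays in a fixed compact subset of $M\setminus Y$. Identify two sequences when $\lim d_j(s_j,s'_j)=0$. This gives a path connected metric space $\Sigma$ and a map $\iota=\lim\iota_j:\Sigma\to M\setminus Y$.

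By Lemma~\ref{lem:graph}, for large $j$ the point $s_j$ is the center of a graph in $\Sigma_j$ whose radius $\rho$ is bounded below in terms of $\dist(\iota_j(s_j),Y)$. This graph contains the $d_j$-ball of radius $\rho/2$ about $s_j$, and near $s_j$ the metric $d_j$ is uniformly comparable to the distance in the $x$-plane. By Lemma~\ref{lem:limit}, every $s\in\Sigma$ thus has a neighbourhood which $\iota$ maps homeomorphically onto an integral disc centered at $\iota(s)$, with radius bounded below in terms of $\dist(\iota(s),Y)$. So $\Sigma$ is an immersed integral surface, complete in $M\setminus Y$.
\end{proof}

\begin{rem}
Pulling back almost integral manifolds is a classical device \cite{HPS,BBI,LTW1}, and confining a failure of integrability to isolated holes is reminiscent of Thurston's construction of foliations \cite{Th}. The point here is that in rank two the holes can be taken to be finitely many \emph{points}. Their preimages under a diffeomorphism cannot fill any open set.
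\end{rem}

\subsection{Bounded center area implies integrability}\label{sec:reduction}
In the setting of Theorem~\ref{thm:area} put $E=E^s\oplus E^c$; flatness refers to this bundle. Near $w_0\in M$ use the coordinates $(\xi,x,z)\in E^s_{w_0}\times E^c_{w_0}\times F_{w_0}$ given by $\exp_{w_0}$.

\begin{prop}\label{prop:discs}
For every small $\alpha>0$ there is $r_0>0$ with the following property. For all $r\le r_0$, $w_0\in M$ and $n\ge0$ there is a $C^1$ disc
\[
S_n=\{(0,x,u_n(x)):|x|\le r/2\},\qquad u_n(0)=0,\quad \|Du_n\|\le\tfrac12,
\]
such that $\varphi^n(S_n)$ is within $C\alpha$ of $E^c$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
We thicken $S_n$ in the stable direction. Let $G$ be a smooth bundle of the same rank as $E^s$ and within $\alpha$ of it. The map $\exp:G\to M$ is smooth. So there is $\delta_1>0$, independent of $n$, such that its restriction to the vectors of length at most $\delta_1$ based on $\varphi^n(S_n)$ is a $C\alpha$-flat immersion, whose fibres are discs within $2\alpha$ of $E^s$. Take $r$ much smaller than $\delta_1$ and compose this immersion with $\varphi^{-n}$, for large $n$.

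The result is $C\theta^n\alpha$-flat. Its fibres are within $C\theta^n\alpha$ of $E^s$, and have intrinsic radius at least $\delta_1$ because $\varphi^{-n}$ expands them. So the fibre through $s\in S_n$ contains the graph of a $\frac12$-Lipschitz function of $\xi$, $|\xi|\le r/10$, which depends continuously on $s$. These graphs form a compact immersed manifold $W_n$. On its boundary either $|\xi|=r/10$ or $|x|\ge r/2-r/20$. The projection $(\xi,x)$ is a local homeomorphism on the interior of $W_n$, and every segment from the origin in the open ball of radius $r/10$ lifts without reaching $\partial W_n$. Thus $W_n$ contains a graph over this ball through $w_0$. Lemma~\ref{lem:limit} now gives an integral disc of $E$ through $w_0$, whose size does not depend on $w_0$.
\end{proof}

\section{Surfaces made of triangles}\label{sec:triangles}

In this section we prove Proposition~\ref{prop:punctured}. The surface is a tree of almost equilateral triangles with vertices in $X$. Each new vertex is placed at the average height of the opposite edge, which halves the error in slope. The vertices are then removed, so nothing has to close up around them.

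We may assume that $\alpha\le1/10$ and that $M$ is a Riemannian submanifold of some $\mathbb R^d$. Let $\pi$ be the nearest point projection onto $M$. Put $\eta=\alpha/100$, let $L>0$ be small, and set $\delta=\eta L/10$. We write $o(1)$ and $o(L)$ for errors as $L\to0$, uniform over $M$. On the ball of radius $3L$ about $a\in M$, the planes of $E$ are within $o(1)$ of $E_a$, and $D\pi$ differs by $o(1)$ from the orthogonal projection onto $T_aM$.

Call a segment $[a,b]\subset\mathbb R^d$ \emph{admissible} if $a,b\in X$,
\[
0.9L\le|b-a|\le1.1L,\qquad\text{and}\qquad \dist(b-a,E_a),\ \dist(b-a,E_b)\le\eta L .
\]

\begin{lem}\label{lem:vertex}
Suppose $L$ is small. Let $[a,b]$ be admissible, and let $\nu$ be either of the two unit vectors of $E_a$ orthogonal to $b-a$. There is $v\in X$ such that $[a,v]$ and $[b,v]$ are admissible and $\langle v-a,\nu\rangle>0$.
\end{lem}

\begin{proof}
The point $v^*=\frac12(a+b)+\frac{\sqrt3}2L\nu$ is within $o(L)$ of $M$. Choose $v\in X$ with $|v-v^*|\le\delta+o(L)$. Then $\langle v-a,\nu\rangle>0$. The lengths $|v^*-a|=|v^*-b|$ lie between $0.97L$ and $1.03L$, so the new segments have admissible lengths. Since $\nu\in E_a$, both $v-a$ and $v-b$ are at distance at most
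\[
\tfrac12\eta L+\delta+o(L)=0.6\,\eta L+o(L)
\]
from $E_a$. Up to $o(L)$, the same holds with $E_b$ or $E_v$ in place of $E_a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:punctured}]
Take an equilateral triangle of side $L$ in $y+E_y$ centered at $y$, and points $a_1,a_2,a_3\in X$ within $\delta+o(L)$ of its vertices. The three segments $[a_i,a_j]$ are admissible. The first cell of our surface is the union of the three flat triangles $[y,a_i,a_j]$, and its free edges are the $[a_i,a_j]$.

Suppose that $[a,b]$ is a free edge of a triangle $[a,b,c]$ already constructed. Choose $\nu$ with $\langle c-a,\nu\rangle<0$ and apply Lemma~\ref{lem:vertex}. Attach the flat triangle $[a,b,v]$ along $[a,b]$, as a new cell with free edges $[a,v]$ and $[b,v]$. Do this for every free edge, indefinitely, making no other identifications. Remove all the vertices except the center $y$ of the first cell. What remains is a connected Hausdorff surface $\Sigma$ with a piecewise affine map to $\mathbb R^d$. Let $\iota$ be the composition of this map with $\pi$.

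Every triangle has altitudes at least $L/4$, and its edge vectors are at distance at most $\eta L+o(L)$ from the nearby planes of $E$. So its plane is within $10\eta$ of those planes. In particular $\langle c-a,\nu\rangle\neq0$ above, and the choice of $\nu$ is possible. By this choice, the orthogonal projections to $a+E_a$ of two adjacent triangles lie on opposite sides of their common edge. Near every point of $\Sigma$, including the center of the first cell, the piecewise affine map therefore parametrizes a graph of slope at most $\alpha/5$ over a nearby plane of $E$. By the estimate on $D\pi$, the map $\iota$ is $\alpha$-flat if $L$ is small.

It remains to check completeness. Let $0<\kappa<L$, and let $s\in\Sigma$ satisfy $\dist(\iota(s),X)\ge\kappa$. All removed vertices belong to $X$, and the angles of the cells exceed $45^\circ$. So a path of length $\kappa/10$ starting at $s$ stays away from the removed vertices, and cannot cross a cell from one edge to another. The closed ball of radius $\kappa/10$ about $s$ is therefore compact. A path of finite length whose image converges to a point of $M\setminus X$ eventually stays in such a ball, and hence converges.
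\end{proof}

\begin{rem}
If $\varphi$ preserves volume, the integral discs in Theorem~\ref{thm:two} can be taken of uniform size. Indeed, let $B$ be a ball whose volume is less than that of every ball of radius $\delta/2$. For each $n$ we can choose $X$ outside $\varphi^n(B)$, and the pulled back surfaces are then complete in $B$.
\end{rem}

\section{Surfaces with bounded center area}\label{sec:area}

In this section we prove Proposition~\ref{prop:discs}. The disc must now be built inside the slice $\{\xi=0\}$, whose iterates may be too narrow to contain the triangles of Section~\ref{sec:triangles}. We use instead pieces cut out of the slice by small flat discs, and glue them in the pattern of a tree along short curves. Short curves exist if the pieces have small area. Conversely, once the gluing is complete the resulting surface is a graph, and \eqref{eq:area} shows that it has small area. An induction on $n$ breaks this circle.

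\subsection{Plaques}
Fix a small $\alpha>0$. A \emph{plaque} of radius $t$ centered at $y$ is a $100\alpha$-flat disc which, in the adapted chart at $y$, is the graph of a $C^1$ function $g$ on $\{v\in E_y:|v|\le t\}$ with $g(0)=0$.

\begin{lem}\label{lem:plaque}
There is $R>0$ such that the discs of radius $R$ with $g=0$ are $\alpha$-flat and the following holds. Let $\Pi$ be a plaque of radius at most $R$, $y\in\Pi$, $t\le R/4$ and $\beta\in\{\alpha,10\alpha\}$. Suppose that $B(y,4t)$ misses $\partial\Pi$ and that $\Pi$ is $\beta$-flat in this ball. Then there is a $10\beta$-flat plaque of radius $R$ centered at $y$ which coincides with $\Pi$ in $B(y,t)$ and is $\alpha$-flat outside $B(y,3t)$.
\end{lem}

\begin{proof}
Take $R$ so small that, at the scale $R$, the oscillation of $E$ and the distortion of adapted charts are much less than $\alpha$. In the chart at $y$, the part of $\Pi$ over $\{|v|\le2t\}$ is the graph of a function $g$ with $g(0)=0$ and $\|Dg\|\le1.1\beta$. Multiply $g$ by a cutoff which is $1$ for $|v|\le t$, vanishes near $|v|\ge2t$, and has gradient at most $2/t$. Extend the product by zero. Its derivative has norm at most $5.5\beta$.
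\end{proof}

\subsection{Traces}
Fix $w_0$, with the coordinates of Section~\ref{sec:reduction}, and for small $r$ put
\[
\Omega=\{(0,x,z):|x|+|z|<r\},\qquad \Phi_n=\varphi^n|_\Omega .
\]
The slice $\Omega$ is within $\alpha$ of $E^c\oplus F$, so by domination $\Phi_k(\Omega)$ is within $C\theta^k\alpha$ of $E^c\oplus F$. In particular $\Phi_n$ is transverse to all plaques. The \emph{trace} $\Phi_n^{-1}(\Pi)$ of a plaque is therefore a $C^1$ surface in $\Omega$, away from $\Phi_n^{-1}(\partial\Pi)$. Its length and area \emph{at time $n$} are those of its image under $\Phi_n$.

If $Q$ is a tangent plane to the trace, then $D\varphi^kQ$ is the intersection of tangent spaces to $\Phi_k(\Omega)$ and to $\varphi^{k-n}(\Pi)$. With \eqref{eq:cone} this gives
\begin{equation}\label{eq:angles}
D\varphi^kQ\ \text{ is within }\ C\alpha(\theta^k+\theta^{n-k})\ \text{ of } E^c,\qquad 0\le k\le n .
\end{equation}
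For $k=0$, and $\alpha,r$ small, it follows that $|dz|\le|dx|/2$ on $Q$. At each point, the logarithm of the Jacobian of $D\varphi$ on a $2$-plane is a Lipschitz function of the plane, with a uniform constant. Summing \eqref{eq:angles} over $k$ and using \eqref{eq:area}, we get
\begin{equation}\label{eq:jac}
\big|\det(D\varphi^n|_Q)\big|\le C .
\end{equation}

An \emph{$n$-surface} is a connected Hausdorff surface $\Sigma$, without boundary, with a map $\iota:\Sigma\to\Omega$ which is complete in $\Omega$ and is locally a homeomorphism onto an open subset of the trace $\Phi_n^{-1}(\Pi)$ of some plaque. The plaque may vary from point to point.

\begin{lem}\label{lem:star}
The image of an $n$-surface is the graph of a $C^1$ function of $x$. Its area at time $n$ is at most $A:=C_0r^2$, where $C_0$ does not depend on $n$, $r$ or $w_0$. If it contains the origin, then it contains a graph over $\{|x|\le r/2\}$.
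\end{lem}

\begin{proof}
The map $x\circ\iota$ is a local homeomorphism. Starting at $s\in\Sigma$, lift the segment from $x(\iota(s))$ to $0$. Along the lift $|x|+|z|$ decreases, because $|dz|\le|dx|/2$. By completeness the whole segment lifts. Its endpoint depends continuously on $s$ and lies in the discrete set $(x\circ\iota)^{-1}(0)$, so it is a point $o$ independent of $s$. Hence $s$ is the endpoint of the unique lift from $o$ of the reversed segment, and $x\circ\iota$ is injective. The area bound follows from \eqref{eq:jac}.

If $\iota(o)$ is the origin, then along lifts of rays from $o$ we have $|x|+|z|\le\frac32|x|$. These lifts therefore exist up to $|x|=r/2$.
\end{proof}

\subsection{The induction}
By \eqref{eq:cone} there is $N\geq1$ such that $\varphi^{-N}$ takes $100\alpha$-flat discs to $\alpha$-flat discs. Let $\Lambda\ge1$ be a Lipschitz constant for all $\varphi^k$ with $|k|\le N$, and put
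\[
R'=\frac R{4\Lambda},\qquad \ell=\frac{R'}{100\Lambda},\qquad \varepsilon=\frac\ell{100}.
\]
Choose $r_0$ so small that, for $r\le r_0$,
\begin{equation}\label{eq:r}
\Lambda^2A\le\varepsilon\ell/4\qquad\text{and}\qquad \Lambda\diam\Omega<R'/4 .
\end{equation}

\begin{lem}\label{lem:induction}
Let $n\ge0$, and let $\Pi_0$ be an $\alpha$-flat plaque of radius $R'$ centered at $y_0$. Then every component $U$ of $\Phi_n^{-1}\big(\Pi_0\cap B(y_0,R'/2)\big)$ is contained in the image of an $n$-surface. In particular, $U$ has area at most $A$ at time $n$.
\end{lem}

Applying this to the plaque with $g=0$ centered at $\varphi^n(w_0)$, we get an $n$-surface through the origin. Lemma~\ref{lem:star} and \eqref{eq:angles} then give Proposition~\ref{prop:discs}. So it only remains to prove Lemma~\ref{lem:induction}.

\begin{proof}[Proof of Lemma~\ref{lem:induction}]
If $n<N$, then by \eqref{eq:r} the set $\Phi_n(\Omega)$ misses $\partial\Pi_0$. The trace of $\Pi_0$ is then a surface without boundary which is closed in $\Omega$, and each of its components is an $n$-surface.

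Now let $n\ge N$ and assume the Lemma at time $n-N$. Write $\Phi=\Phi_n$. Lengths and areas are measured at time $n$ unless stated otherwise.

\smallskip
\emph{Step 1: small pieces have small area.} Let $\Pi$ be a $10\alpha$-flat plaque of radius at most $R$, and let $y\in\Pi$ be at distance at least $12\ell$ from $\partial\Pi$. We claim that every component of $\Phi^{-1}(\Pi\cap B(y,3\ell))$ has area at most $\varepsilon\ell/4$.

By Lemma~\ref{lem:plaque} with $t=3\ell$, we may replace $\Pi$ by a plaque $\Pi'$ of radius $R$ centered at $y$. The disc $\varphi^{-N}(\Pi')$ is $\alpha$-flat, and its boundary is at intrinsic distance at least $4R'$ from $y''=\varphi^{-N}(y)$. It therefore contains a plaque $\Pi''$ of radius $R'$ centered at $y''$. By the choice of $\ell$,
\[
\varphi^{-N}\big(\Pi'\cap B(y,3\ell)\big)\subset\Pi''\cap B(y'',R'/2).
\]
By induction our component has area at most $A$ at time $n-N$, and hence at most $\Lambda^2A\le\varepsilon\ell/4$ at time $n$.

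\smallskip
\emph{Step 2: cells.} Let $\Pi$ and $y$ be as in Step 1, and let $c$ be a connected subset of the trace of $\Pi$ whose image lies within distance $\varepsilon$ of $y$. Let $U'$ be the component of $\Phi^{-1}(\Pi\cap B(y,3\ell))$ containing $c$. Give $U'$ a compatible smooth structure, and choose a smooth function $f$ on it with
\[
|f-\dist(\Phi(\cdot),y)|<\varepsilon,\qquad |df|\le2 .
\]
By the coarea formula, Sard's theorem and Step 1, some regular value $\tau\in(\ell,2\ell)$ has a level set of length at most $\varepsilon$. The component $D$ of $\{f\le\tau\}$ containing $c$ will be called a \emph{cell} around $c$, with plaque $\Pi$ and center $y$.

It is a surface with boundary, is closed in $\Omega$, and contains $c$ in its interior. We call the components of $\partial D$ its \emph{exits}. Each exit is a $C^1$ line or circle, closed in $\Omega$, of length at most $\varepsilon$, and co-oriented out of $D$. Its image lies at distance between $\ell-\varepsilon$ and $2\ell+\varepsilon$ from $y$.

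\smallskip
\emph{Step 3: gluing.} Pick $w\in U$. The first \emph{block} is a cell around $\{w\}$, with plaque $\Pi_0$ and center $\Phi(w)$. Suppose that $c$ is an exit of a block already constructed, with plaque $\Pi$. Pick $y\in\Phi(c)$ and choose a plaque $\Pi'$ as follows.
\begin{itemize}
\item If $\Pi=\Pi_0$ and $y\in B(y_0,2R'/3)$, put $\Pi'=\Pi_0$.
\item Otherwise, let $\Pi'$ be given by Lemma~\ref{lem:plaque} with $t=5\varepsilon$ and $\beta=\alpha$.
\end{itemize}
We check that Lemma~\ref{lem:plaque} applies in the second case. The ball $B(y,20\varepsilon)$ misses $\partial\Pi$, because $y$ is within $3\ell$ of the previous center. The plaque $\Pi$ is $\alpha$-flat in this ball. This is clear if $\Pi=\Pi_0$. Any other $\Pi$ is $\alpha$-flat at distance more than $15\varepsilon$ from its center, and $y$ is at distance at least $99\varepsilon$ from that center. Thus all our plaques are $10\alpha$-flat; the errors do not accumulate. In both cases $\Pi'=\Pi$ in $B(y,5\varepsilon)$, and $y$ is at distance at least $12\ell$ from $\partial\Pi'$.

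Take a cell $D'$ around $c$ with plaque $\Pi'$ and center $y$. Cut it open along $c$. This creates two boundary curves $c^+$ and $c^-$, bordering respectively the positive and the negative side of $c$. Take copies $D'_1,D'_2,\dots$ of the cut cell, and glue $c^-$ in $D'_i$ to $c^+$ in $D'_{i+1}$ for all $i\geq1$, as in the Riemann surface of the logarithm. The result is a new block, with plaque $\Pi'$. Its \emph{entrance} is the curve $c^+$ in $D'_1$, and its exits are all the copies of the exits of $D'$. Glue its entrance to the exit $c$ of the old block, and call it a \emph{child} of that block.

Repeat this for every exit of every block. Each boundary curve is then glued to exactly one other, and at each gluing the two sides are the two sides of a curve in a single trace. Let $\Sigma$ be the component containing $w$ of the resulting Hausdorff surface. The natural map $\iota:\Sigma\to\Omega$ is locally a homeomorphism onto an open subset of a trace.

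\smallskip
\emph{Step 4: completeness.} Let $\gamma:[0,1)\to\Sigma$ have finite length, and suppose that $\iota\circ\gamma$ converges to $w'\in\Omega$. Discarding an initial part, assume that its length is less than $\varepsilon$. The images of the entrance and of the exits of any block are more than $\ell/2$ apart. So there is a block $B$ such that $\gamma$ stays in $B$ and its children, and visits a child only within distance $\varepsilon$ of its entrance. There the plaque of the child coincides with that of $B$. Hence $\iota\circ\gamma$ lies in the trace $Z$ of the plaque of $B$, away from its boundary, and $w'\in Z$.

The exits of the cell of $B$, together with the curve along which that cell was cut, form a closed one-dimensional submanifold $\Gamma$ of $Z$. Choose a disc $\Delta\subset Z$ about $w'$, of diameter less than $\varepsilon$, which is either disjoint from $\Gamma$ or divided into two halves by a single arc of $\Gamma$. A tail of $\iota\circ\gamma$ lies in $\Delta$. Over $\Delta$, the only cuts which this tail can meet run along that arc, and each copy of one half is glued to exactly one copy of the other. So the tail of $\gamma$ lies in a subset of $\Sigma$ which $\iota$ maps homeomorphically onto $\Delta$, and $\gamma$ converges. Thus $\Sigma$ is an $n$-surface.

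\smallskip
\emph{Step 5: the image contains $U$.} Take a $C^1$ path in $U$ starting at $w$, and lift it to $\Sigma$ as far as possible. Any exit crossed by the lift has its image in $B(y_0,R'/2+\varepsilon)\subset B(y_0,2R'/3)$. So the lift only visits blocks whose plaque is $\Pi_0$. There $\iota$ is a local homeomorphism onto an open subset of the trace of $\Pi_0$, and the lift can always be continued a little further. By completeness it is defined along the whole path. Hence $U\subset\iota(\Sigma)$, and Lemma~\ref{lem:star} gives the bound on its area.
\end{proof}

\end{document}
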